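# The exact determinantal complexity of power sums

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $x_1^d+\dots+x_n^d$ has determinantal complexity exactly $(d-1)\lceil n/2\rceil+1$ for all $n\ge5$ and $d\ge2$, over every algebraically closed field whose characteristic does not divide $d$. The best previous asymptotic lower bound was $(n-1)(d-1)/(4e)$. More generally, a polynomial of degree $d$ whose leading form has singular locus of codimension $c\ge5$ has determinantal complexity at least $(d-1)\lceil c/2\rceil+1$, in every characteristic. The proof replaces Bézout counting by the residue theorem on a curve.

## 1. Introduction

The *determinantal complexity* $\operatorname{dc}(f)$ of $f\in k[x_1,\dots,x_n]$ is the least $m$ such that
$$f=\det M(x),\qquad M(x)=M_0+\sum_{j=1}^n x_jM_j,\qquad M_j\in k^{m\times m}.$$
Write $P_{n,d}=x_1^d+\dots+x_n^d$. For a form $g$ of degree at least $2$, let $c(g)$ be the codimension in $\bar k^n$ of its singular locus
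$$\{g=\partial_1g=\dots=\partial_ng=0\}.$$
Thus $c(P_{n,d})=n$ when $\operatorname{char}k\nmid d$.

### Previous results

Alper, Bogart and Velasco [ABV] proved $\operatorname{dc}(g)\ge c(g)+1$ for forms of degree at least $3$ with $c(g)\ge5$. Kumar and Volk [KV1] proved $\operatorname{dc}(P_{n,n})\ge1.5n-3$.

In 2026, Sheshadri [S1] proved $\operatorname{dc}(P_{n,n})\ge(n-1)^2/(4e)$ over $\mathbb C$, and Kumar and Volk [KV2] gave a short proof of an $\Omega(n^2)$ bound. The strongest general bound I know of is Sheshadri's [S2]: a complex form $g$ of degree $d$ with $c(g)\ge3$ satisfies
$$\operatorname{dc}(g)\ge\frac{(c(g)-1)(d-1)}{4e}.\tag{1}$$
The bounds of [S1, S2] also hold for border complexity. These proofs count solutions of a polynomial system, and [S2] shows that this method cannot give more than $(1+o(1))n^2/(4e)$ for $P_{n,n}$. I have not been able to consult the recent preprint [LB] and make no comparison with it.

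There are also related results in restricted models. Kumar [Ku] showed that a *homogeneous* algebraic branching program for $P_{n,d}$ needs $(d-1)\lceil n/2\rceil$ internal vertices. Chatterjee, Kumar, She and Volk [CKSV] proved an $\Omega(n^2)$ bound for layered programs computing $P_{n,n}$. Sheshadri [S3] proved $m\ge2d-1$ for representations of an irreducible form that have a free cokernel.

### New results

**Theorem 1.** Let $k$ be algebraically closed and let $d\ge2$ with $\operatorname{char}k\nmid d$. Then
$$\operatorname{dc}(x_1^d+\dots+x_n^d)=\begin{cases}d,&1\le n\le4,\\[2pt] (d-1)\lceil n/2\rceil+1,&n\ge5.\end{cases}$$

In particular, the polynomial $\sum_i x_i^n$ of [KV2] has determinantal complexity exactly $(n-1)\lceil n/2\rceil+1$ for $n\ge5$. The cases $n\le4$ are elementary, quadrics were treated in [MR], and the case $d=3$ with $n$ even follows from [ABV]. The upper bound is standard. The lower bound is a special case of the next theorem.

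**Theorem 2.** Let $k$ be any field. Let $f\in k[x_1,\dots,x_n]$ have degree $d\ge2$, and let $f^{\rm top}$ be its homogeneous part of degree $d$. If $c=c(f^{\rm top})\ge5$, then
$$\operatorname{dc}(f)\ge(d-1)\lceil c/2\rceil+1.$$

This improves (1) by an asymptotic factor of $2e$. By Theorem 1, it is best possible for every $c\ge5$ and $d\ge2$, and the hypothesis $c\ge5$ cannot be weakened to $c\ge4$. It concerns exact representations, and no new border bound is claimed.

An *algebraic branching program* (ABP) is an acyclic directed graph with a source, a sink and affine-linear edge labels. It computes the sum, over all source–sink paths, of the product of the labels. We do not assume that it is layered or homogeneous.

**Corollary 3.**

(a) For $k,d$ as in Theorem 1 and $n\ge5$, the smallest ABP for $P_{n,d}$ has exactly $(d-1)\lceil n/2\rceil$ internal vertices.

(b) Let $\mathrm{IMM}_{w,d}$ be the $(1,1)$ entry of a product of $d$ generic $w\times w$ matrices. Over every field, for $w\ge3$ and $d\ge2$,
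$$\operatorname{dc}(\mathrm{IMM}_{w,d})=\operatorname{dc}\Big(\sum_{i=1}^w\prod_{j=1}^dx_{ij}\Big)=w(d-1)+1.$$

### Idea of the proof

We reduce to $c=n=2r+1$. As in [S1, KV2], we study a kernel vector $v$ of $M$ on the $2r$-dimensional hypersurface $X=\{f=0\}$, and use Jacobi's formula. As in [S3], unique factorization makes $v$ a global polynomial vector.

We cut $X$ down to a finite scheme $\Gamma$ using $r$ linear forms in $v$ and $r$ partial derivatives of $f$. Then we write down a determinant $\Theta$ that separates one point of $\Gamma$ from the others. The residue theorem forces such a function to grow quickly at infinity.

We have no useful bound on the growth of $v$. However, $v$ occurs exactly $r$ times in $\Theta$ and exactly $r$ times in the equations of $\Gamma$, so its contribution cancels. What remains is the inequality $m>(r+1)(d-1)$.

## 2. Standard tools

In Sections 2 and 3, $k$ is algebraically closed. We use two results from commutative algebra.

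**Fact A** (Grothendieck [SGA2, XI, Cor. 3.14]). A local complete intersection ring that is regular at all primes of height at most $3$ is a unique factorization domain.

**Fact B** (Wiebe [Wi]; see also [BH, §2.3]). Let $(R,\mathfrak m)$ be a regular local ring of dimension $N$. Let $t\in R^N$ be a vector whose entries generate $\mathfrak m$, and let $T\in R^{N\times N}$. If the entries of $Tt$ generate an $\mathfrak m$-primary ideal $I$, then $\det T$ generates the socle of $R/I$. In particular, $\det T\notin I$.

The next lemma is the residue theorem in its Cayley–Bacharach form (compare [EGH]). We allow nonreduced schemes so that the argument works in every characteristic.

**Lemma 4.** Let $C$ be a projective local complete intersection scheme of pure dimension one, with dualizing sheaf $\omega_C$. Let $\Gamma\subset C$ be an effective Cartier divisor, let $y\in\Gamma$, and let $\eta\in H^0(C,\omega_C(\Gamma))$. If $\eta|_\Gamma$ is annihilated by the ideal of $y$ in $H^0(\mathcal O_\Gamma)$, then $\eta|_\Gamma=0$.

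*Proof.* Apply $\operatorname{Hom}(-,\omega_C)$ to $0\to\mathcal O_C(-\Gamma)\to\mathcal O_C\to\mathcal O_\Gamma\to0$. This gives an exact sequence
$$H^0(\omega_C(\Gamma))\longrightarrow H^0(\omega_C(\Gamma)|_\Gamma)=\operatorname{Ext}^1(\mathcal O_\Gamma,\omega_C)\longrightarrow\operatorname{Ext}^1(\mathcal O_C,\omega_C).$$
Serre duality [Ha, III.7.6] identifies the middle term with $H^0(\mathcal O_\Gamma)^*$ as an $H^0(\mathcal O_\Gamma)$-module. It identifies the last map with the transpose of $H^0(\mathcal O_C)\to H^0(\mathcal O_\Gamma)$.

Hence $\eta|_\Gamma$ is a linear functional on $H^0(\mathcal O_\Gamma)$ that vanishes on constants. By hypothesis it also vanishes on the ideal of $y$. These two subspaces span $H^0(\mathcal O_\Gamma)$. ∎

**Lemma 5.** Let $U$ be a smooth variety and $B\subset U$ a smooth reduced divisor. Let $E_1,\dots,E_N$ be divisors supported on $B$, and let $\psi_i$ be a rational function in $H^0(U,\mathcal O(E_i))$. Then $d\psi_1\wedge\dots\wedge d\psi_N$ is a section of $\Omega_U^N(E_1+\dots+E_N+B)$.

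*Proof.* This is clear away from $B$. Near a point of $B$, let $t$ be an equation of $B$. Write $E_i=a_iB$ and $\psi_i=t^{-a_i}\psi_i'$, with $\psi_i'$ regular. Then
$$d\psi_i=t^{-a_i}\Big(d\psi_i'-a_i\psi_i'\,\frac{dt}{t}\Big).$$
The factor $dt/t$ occurs at most once in each nonzero term of the wedge product. ∎

## 3. The lower bound

**Proposition 6.** Let $n=2r+1\ge5$, and let $f\in k[x_1,\dots,x_n]$ have degree $d\ge2$ with $c(f^{\rm top})=n$. If $f=\det M(x)$ for an affine-linear matrix of size $m$, then
$$m\ge(r+1)(d-1)+1.$$

The proof occupies this section.

Let $F(x_0,\dots,x_n)$ be the homogenization of $f$. Put $\overline X=\{F=0\}\subset\mathbb P^n$ and $X=\{f=0\}\subset\mathbb A^n$. By hypothesis, $\partial_1F,\dots,\partial_nF$ have no common zero on $\overline X\cap\{x_0=0\}$. Their common zero set on $\overline X$ is therefore finite, and it equals $\operatorname{Sing}X=\operatorname{Sing}\overline X$. A projective hypersurface of dimension at least two with finite singular locus is integral and normal. So $\overline X$ is a normal variety of dimension $2r$.

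### Step 1. A global kernel vector

**Lemma 7.** The matrix $M(x)$ has rank $m-1$ at every $x\in X$. There are vectors $v,q\in k[x]^m$ such that $Mv=fq$ and $v(x)\ne0$ for every $x\in X$.

*Proof.* The first assertion is an argument of von zur Gathen [vzG], also used in [ABV]. Jacobi's formula states that
$$\partial_jf=\operatorname{tr}(\operatorname{adj}(M)M_j).\tag{2}$$
So the locus $\{\operatorname{rank}M\le m-2\}$ lies in the finite set $\operatorname{Sing}X$. Every component of this determinantal locus has codimension at most $4$ in $\mathbb A^n$. Since $n\ge5$, the locus is empty.

It follows that $\ker(M|_X)$ is a line subbundle of $\mathcal O_X^m$. We show that $\operatorname{Pic}X=0$.

The normal graded ring $S=k[x_0,\dots,x_n]/(F)$ has dimension $n$. Its singular locus has dimension at most $1$, hence codimension at least $4$. By Fact A, its localization at the irrelevant ideal is factorial. A normal positively graded domain over a field has the same class group as this localization [Fo, §10], so $S$ is factorial. Thus $\operatorname{Spec}S[1/x_0]\cong X\times\mathbb G_m$ has trivial Picard group, and so does its retract $X$.

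The kernel bundle therefore has a nowhere vanishing section. Lift it to $v\in k[x]^m$. Then $Mv$ vanishes on $X$, so it is divisible by $f$. ∎

Let $\varphi:X\to\mathbb P^{m-1}$ be the morphism $x\mapsto[v(x)]$.

**Lemma 8.** The image of $\varphi$ has dimension at least $r$.

*Proof.* The fibre over $[a]$ is $\{x:M(x)a=0\}$. If nonempty, it is an affine subspace contained in $X$, so $f^{\rm top}$ vanishes on its direction space $\Lambda$.

Suppose $\Lambda$ is cut out by independent linear forms $\mu_1,\dots,\mu_s$. Then $f^{\rm top}=\sum_{i\le s}\mu_ig_i$ for forms $g_i$ of degree $d-1\ge1$. The common zeros of all the $\mu_i$ and $g_i$ are singular points of $f^{\rm top}$. Hence $2s\ge n$, which gives $\dim\Lambda=n-s\le r$.

All fibres thus have dimension at most $r$, while $\dim X=2r$. ∎

### Step 2. A curve and a finite scheme

Let $Y$ be the normalization of the closure of the graph of $\varphi$ in $\overline X\times\mathbb P^{m-1}$. It is projective. The projection $\pi:Y\to\overline X$ is an isomorphism over $X$, so we regard $X$ as an open subset of $Y$. We use three divisors on $Y$.

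* $H=\pi^*\{x_0=0\}$ is an effective Cartier divisor with support $Y\setminus X$. A polynomial of degree at most $j$ defines a section of $\mathcal O_Y(jH)$.
* $B=H_{\rm red}$. Thus $B\le H$.
* $P$ is the Cartier divisor for which the coordinates of $v$, viewed as rational functions, generate $\mathcal O_Y(P)$. It exists because $\varphi$ extends to $Y$. It is supported on $B$ because $v$ is regular and nowhere zero on $X$.

Put $\Sigma=\operatorname{Sing}Y\cup\operatorname{Sing}B$ and $U=Y\setminus\Sigma$. Since $Y$ is normal and $B$ is reduced, $\dim\Sigma\le2r-2$.

We repeatedly use the following observation. If a linear system has no base point on a nonempty closed set, then a general member contains no component of that set, and so lowers its dimension.

Choose general linear forms $\ell_1,\dots,\ell_r$ on $k^m$. Regard $\lambda_i=\ell_i(v)$ as a section of $\mathcal O_Y(P)$, and let $Z_j\subset Y$ be the zero scheme of $\lambda_1,\dots,\lambda_j$. This linear system has no base points. Hence $Z_j$ meets each of $Y$, $B$ and $\Sigma$ in codimension at least $j$, and $Z_1$ misses the finite set $\operatorname{Sing}X$. Also $Z_r\cap X\ne\emptyset$, because by Lemma 8 a general linear space of codimension $r$ meets the constructible set $\varphi(X)$.

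The directional derivatives of $f$ form a linear system of sections of $\mathcal O_Y((d-1)H)$ with base locus $\operatorname{Sing}X$. Since $r\ge2$, this system has no base point on $Z_{r-1}$. Make a general linear change of the coordinates $x_1,\dots,x_n$, and write $f_i=\partial_if$. Regarding the $f_i$ as sections of this line bundle, define closed subschemes of $Y$ by
$$C=Z_{r-1}\cap\{f_1=\dots=f_r=0\},\qquad\Gamma=Z_r\cap\{f_1=\dots=f_r=0\}.$$
They are cut out by $2r-1$ and $2r$ equations, respectively. The general choices give
$$\dim C\le1,\qquad C\cap\Sigma=\emptyset,\qquad C\cap B\text{ is finite},\qquad\Gamma\text{ is finite},\qquad\Gamma\cap B=\emptyset.$$
The $n$-th coordinate direction can be chosen after the first $r$. So we may also assume that
$$\text{the section }f_n\text{ of }\mathcal O_Y((d-1)H)\text{ is nonzero at every point of }C\cap B.\tag{3}$$

The scheme $\Gamma$ is nonempty. Indeed, $Z_r\cap X$ is nonempty of dimension $r$, so the projective set $\pi(Z_r)$ meets $\{\partial_1F=\dots=\partial_rF=0\}$.

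Thus $C$ is a projective local complete intersection of pure dimension one in the smooth variety $U$. The scheme $\Gamma$ is the effective Cartier divisor $\{\lambda_r=0\}$ on $C$, and it lies in the smooth locus of $X$. The adjunction formula gives
$$\omega_C(\Gamma)\cong\mathcal L|_C,\qquad\text{where}\quad\mathcal L=\omega_U\big(rP+r(d-1)H\big).\tag{4}$$

### Step 3. A determinant that isolates one point

Fix $y\in\Gamma$. Put $v_y=v(y)$, and choose $u\ne0$ in $k^m$ with $u^TM(y)=0$. Since $M(y)$ has rank $m-1$, its adjugate is a nonzero multiple of $v_yu^T$. By (2), the vector $(u^TM_jv_y)_{j\le n}$ is a nonzero multiple of $\nabla f(y)\ne0$. Therefore
$$\ell_i(v_y)=0\ \text{ and }\ u^TM_iv_y=0\quad(1\le i\le r),\qquad u^TM_jv_y\ne0\ \text{ for some }j\in[n].\tag{5}$$

Choose a linear form $\ell_0$ such that $\ell_0(v_y)=1$ and $h=\ell_0(v)$ is nonzero at every point of $\Gamma$. Let $W=\ker\ell_0$, so that $k^m=kv_y\oplus W$. Define polynomials
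$$G_j(x)=u^TM_jv(x)\qquad(1\le j\le n).$$

Consider the linear map $A(x):k^n\oplus W\to k^m\oplus k^r\oplus k^r$ given by
$$A(x)(\xi,\zeta)=\begin{pmatrix}\sum_j\xi_jM_jv_y+M(x)\zeta\\[4pt]\big(\ell_i(\zeta)\big)_{1\le i\le r}\\[4pt]\big(\sum_j\xi_j\,\partial_iG_j(x)+h(x)\,u^TM_i\zeta\big)_{1\le i\le r}\end{pmatrix}.\tag{6}$$
Both spaces have dimension $n+m-1=m+2r$. Fix a basis of $W$ and put $\Theta=\det A\in k[x]$.

**Lemma 9.** The image of $\Theta$ in $H^0(\mathcal O_\Gamma)$ is nonzero and is annihilated by the ideal of $y$.

*Proof.* Put $g=u^Tq$. We have the polynomial identity
$$\sum_j(x_j-y_j)G_j=u^T\big(M(x)-M(y)\big)v=fg.$$
Differentiating it gives, for every $i\in[n]$,
$$\sum_j(x_j-y_j)\,\partial_iG_j+G_i\equiv g\,f_i\pmod f.\tag{7}$$
At $x=y$ this reads $u^TM_iv_y=g(y)f_i(y)$. Hence $g(y)\ne0$ by (5).

On $X\cap\{h\ne0\}$, define the $W$-valued function $z=v/h-v_y$, and put $\sigma=(x-y,z)$. We compute the three blocks of $A\sigma$.

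* The first is $(M(x)-M(y))v_y+M(x)(v/h-v_y)=0$.
* The second has entries $\ell_i(z)=\lambda_i/h$, by (5).
* In the third, (5) gives $h\,u^TM_iz=G_i$. So its entries are $gf_i$, by (7).

Thus
$$A\sigma=\big(0;\ \lambda_1/h,\dots,\lambda_r/h;\ gf_1,\dots,gf_r\big).\tag{8}$$
The right side vanishes on the scheme $\Gamma$. Multiplying by $\operatorname{adj}A$ shows that $(x_j-y_j)\Theta=0$ on $\Gamma$ for every $j$. This proves the annihilation statement.

For nonvanishing, let $R=\mathcal O_{X,y}$. It is a regular local ring of dimension $2r$, with maximal ideal $\mathfrak m$. Let $A_1$ consist of the first $m$ rows of $A$. The image of $A_1(y)$ contains $M(y)W=\operatorname{im}M(y)=\ker u^T$. By (5), it also contains a vector outside this hyperplane. So $A_1$ is surjective over $R$, and
$$R^{m+2r}=K\oplus K',$$
where $K=\ker A_1$ is free of rank $2r$ and $A_1:K'\to R^m$ is an isomorphism.

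Choose a basis of $K$, and let $T$ be the $2r\times2r$ matrix of the last two blocks of $A$ restricted to $K$. In this decomposition $A$ is block triangular, so $\Theta$ is a unit times $\det T$.

By (8), $\sigma\in K$. Let $t\in R^{2r}$ be its coordinate vector. Since $K$ is a direct summand, the entries of $t$ generate the same ideal as those of $\sigma$. That ideal is $\mathfrak m$, because the $x_j-y_j$ generate $\mathfrak m$ and $z(y)=0$.

Both $h$ and $g$ are units of $R$. By (8), the entries of $Tt$ therefore generate $(\lambda_1,\dots,\lambda_r,f_1,\dots,f_r)$. This is the $\mathfrak m$-primary ideal of $\Gamma$ at $y$. By Fact B, it does not contain $\det T$. ∎

### Step 4. Poles at infinity

Let
$$\Omega=\frac{dx_1\wedge\dots\wedge dx_{n-1}}{f_n}$$
be the Poincaré residue form. It extends to a nowhere vanishing regular top form on the smooth locus of $X$.

The derivations of $k(X)$ dual to $dx_1,\dots,dx_{n-1}$ are
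$$D_i=\partial_i-\frac{f_i}{f_n}\,\partial_n\qquad(1\le i\le n-1).$$
Let $\widetilde\Theta\in k(X)$ be the determinant obtained from (6) by replacing each $\partial_iG_j$ with $D_iG_j$. Only indices $i\le r$ occur there. So $\widetilde\Theta$ is regular on $X\cap\{f_n\ne0\}$, and on that set
$$\widetilde\Theta\equiv\Theta\pmod{(f_1,\dots,f_r)}.\tag{9}$$

**Lemma 10.** The form $\widetilde\Theta\,dx_1\wedge\dots\wedge dx_{n-1}$ is a section of $\omega_U(rP+mH)$.

*Proof.* Each of the last $r$ rows of the matrix defining $\widetilde\Theta$ is a sum
$$(D_iG_1,\dots,D_iG_n\mid0)+h\cdot(0\mid u^TM_i|_W).$$
Expand the determinant by linearity in these rows. Let $I\subseteq[r]$ be the set of rows in which the first summand is chosen, and put $s=|I|$. Laplace expansion along the rows in $I$ gives
$$\widetilde\Theta=\sum_{I\subseteq[r]}\ \sum_{\substack{J\subseteq[n]\\|J|=|I|}}\pm\,h^{r-s}\,p_{I,J}(x)\,\det(D_iG_j)_{i\in I,\,j\in J}.$$

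Here $p_{I,J}$ is the determinant of a matrix with $n-s$ columns indexed by $\xi$ and $m-1$ columns indexed by $\zeta$. Its first $m$ rows are constant in the $\xi$-columns and affine-linear in the $\zeta$-columns. Its other rows are constant and vanish in the $\xi$-columns. In any nonzero term of this determinant, $n-s$ of the first $m$ rows must be matched with $\xi$-columns. Hence
$$\deg p_{I,J}\le m-n+s,$$
and $p_{I,J}=0$ if this number is negative.

Next,
$$\det(D_iG_j)_{i\in I,\,j\in J}\ dx_1\wedge\dots\wedge dx_{n-1}=\pm\bigwedge_{j\in J}dG_j\ \wedge\bigwedge_{i\in[n-1]\setminus I}dx_i.$$
The functions $h$ and $G_j$ are constant linear combinations of the coordinates of $v$, so they are sections of $\mathcal O(P)$. Each $x_i$ is a section of $\mathcal O(H)$. By Lemma 5, the poles of the $(I,J)$ term are bounded by
$$\underbrace{(r-s)P}_{h^{r-s}}+\underbrace{(m-n+s)H}_{p_{I,J}}+\underbrace{sP+(n-1-s)H+B}_{\text{wedge product}}=rP+(m-1)H+B.$$
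Since $B\le H$, the lemma follows. ∎

### Step 5. Conclusion

Suppose that $m\le(r+1)(d-1)$, that is, $m-d+1\le r(d-1)$.

Let $U'\subset U$ be the open set on which $f_n$ generates $\mathcal O((d-1)H)$. By Lemma 10, $\widetilde\Theta\,\Omega$ is a section over $U'$ of
$$\omega_U\big(rP+(m-d+1)H\big)\subseteq\omega_U\big(rP+r(d-1)H\big)=\mathcal L.$$
Over $U\cap X$ we have $\mathcal L=\omega_U$, and $\Theta\,\Omega$ is a section of it.

By (3), the open sets $U'$ and $U\cap X$ cover $C$. By (9), the two sections have the same restriction to the scheme $C$ on the overlap. They therefore glue, by (4), to a section
$$\eta\in H^0(C,\mathcal L|_C)\cong H^0(C,\omega_C(\Gamma)).$$
The restriction of $\eta$ to $\Gamma$ is $\Theta$ times the local generator $\Omega$. By Lemma 9, it is nonzero and is annihilated by the ideal of $y$. This contradicts Lemma 4 and proves Proposition 6. ∎

## 4. Proofs of the main results

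**Proof of Theorem 2.** Extending the field cannot increase $\operatorname{dc}$, so assume $k$ is algebraically closed. Let $n'=2r+1$ be the largest odd integer at most $c$. Then $n'\ge5$ and $r+1=\lceil c/2\rceil$.

Let $L\subseteq k^n$ be a general linear subspace of dimension $n'$. Since $n'\le c$, the space $\mathbb P(L)$ misses the singular locus of the projective hypersurface $\{f^{\rm top}=0\}$. By Bertini's theorem for hyperplane sections, which holds in every characteristic, it meets the smooth locus transversally. So $f|_L$ has degree $d$, and its leading form satisfies $c(f^{\rm top}|_L)=n'$.

A representation of $f$ restricts to a representation of $f|_L$ of the same size. Proposition 6 now gives the bound. ∎

For the upper bounds we use a standard construction going back to Valiant [Va].

**Lemma 11.** If $f$ has an ABP with $s$ internal vertices, then $\operatorname{dc}(f)\le s+1$.

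*Proof.* Let $N$ be the nilpotent matrix of labels between internal vertices. Let $a$ and $b$ be the vectors of labels from the source and to the sink, and let $a_0$ be the label from source to sink. Since $\det(I-N)=1$,
$$\det\begin{pmatrix}a_0&a^T\\-b&I-N\end{pmatrix}=a_0+a^T(I-N)^{-1}b=a_0+\sum_{j\ge0}a^TN^jb=f.\qquad∎$$

**Proof of Theorem 1 and Corollary 3(a).** Over $k$, the binary form $x^d+y^d$ is a product of $d$ linear forms. So $P_{n,d}$ is a sum of $\lceil n/2\rceil$ such products. Using one path for each product gives an ABP with $(d-1)\lceil n/2\rceil$ internal vertices. By Lemma 11,
$$\operatorname{dc}(P_{n,d})\le(d-1)\lceil n/2\rceil+1.$$
For $n\ge5$, Theorem 2 gives the reverse inequality, because $c(P_{n,d})=n$. Lemma 11 then shows that no smaller ABP exists.

For $n\le4$, write $P_{n,d}=a_1\cdots a_d+b_1\cdots b_d$ with linear forms $a_i,b_i$, allowing $b_i=0$. Take the $d\times d$ matrix with diagonal $a_1,\dots,a_d$, superdiagonal $b_1,\dots,b_{d-1}$, lower left entry $(-1)^{d-1}b_d$, and zeros elsewhere. Its determinant is $P_{n,d}$. The degree gives $\operatorname{dc}(P_{n,d})\ge d$. ∎

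**Proof of Corollary 3(b).** Let $Q=\sum_{i\le w}\prod_{j\le d}x_{ij}$. A point is singular for $Q$ exactly when at least two variables vanish in each of the $w$ monomials. Hence $c(Q)=2w\ge6$ in every characteristic, and Theorem 2 gives $\operatorname{dc}(Q)\ge w(d-1)+1$.

Making the middle matrices diagonal restricts $\mathrm{IMM}_{w,d}$ to $Q$, so $\operatorname{dc}(Q)\le\operatorname{dc}(\mathrm{IMM}_{w,d})$. Finally, $\mathrm{IMM}_{w,d}$ has an ABP with $d-1$ internal layers of $w$ vertices each. Lemma 11 gives $\operatorname{dc}(\mathrm{IMM}_{w,d})\le w(d-1)+1$. ∎
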